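\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\bE}{{\bf E}}
\newcommand{\bP}{{\bf P}}
\newcommand{\real}{{\bf R}}
\newcommand{\Cov}{{\rm Cov}}
\newcommand{\supp}{{\rm supp}\,}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\begin{center}
{\bf\Large A Nearly Diffusive Bound on the Heat Flow\\ in a Chain of Hard Disks}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove the upper bound predicted by Fourier's law, in linear response
and up to a power of the logarithm of the observation time, for a
Hamiltonian chain of colliding hard disks confined to billiard cells.
The geometry is fixed, there is no noise in the bulk, and the bound is
uniform in the length of the chain.
\end{abstract}

\section{Introduction}

According to Fourier's law, the heat current through a chain of $N$
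particles whose ends are kept at temperatures $T_L$ and $T_R$ is of
order $(T_L-T_R)/N$. For a large class of anharmonic chains of {\em
fixed} length, the steady state and its entropy production were
constructed by Eckmann, Pillet and Rey-Bellet \cite{EPR}, and the
Gallavotti-Cohen fluctuation theorem was proved by Rey-Bellet and Thomas
\cite{RT}. These results leave open how the current and its fluctuations
depend on $N$, which is the central question of the subject \cite{BLR}.
The answer depends on the model. Harmonic chains are ballistic, and the
conductivity of momentum conserving chains appears to diverge like a
power \cite{LLP}.

Diffusive bounds are known when noise is added in the bulk \cite{BO},
for certain coupled maps \cite{BK}, and for a harmonic chain driven by an
external chaotic field \cite{CLO}. Among autonomous Hamiltonian systems
the standard candidates for a proof are lattices of {\em locally confined
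hard disks}. They were introduced, and shown to be ergodic, by
Bunimovich, Liverani, Pellegrinotti and Suhov \cite{BLPS}. Gaspard and
Gilbert \cite{GG} found Fourier's law in them numerically and proposed to
derive it in a limit where collisions between disks become rare; see also
\cite{BGNST}, and \cite{DL} for a weak coupling limit in a smooth model.
Peng, Deng and Zou \cite{PDZ} recently carried out this program for a
chain of balls and pistons, taking the rare-collision limit first, at
fixed $N$. At a {\em fixed} geometry we know of no result in the
literature that excludes even ballistic transport in these lattices.

In this paper we consider such a chain at a fixed geometry, with
collisions that need not be rare. We show that its conductivity, measured
over a time $t$, is at most a power of $\log t$, uniformly in $N$. In
particular the conductivity cannot diverge like any power of $t$.

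The difficulty is that no rate of mixing is known for the interacting
system. We replace it by two ingredients. The first is a {\em stability
property}: a polynomially small kick does not change the statistics of the
trajectories. This lets us use the exponential mixing of a {\em single}
cell \cite{BDL} whenever a disk is left alone for a time $(\log t)^2$.
The proof compares trajectories with the same initial and final
positions. This device is used in Lemma~A of \cite{PDZ}, and we need a
version with polynomial dependence on $N$ and $t$. The idea of shadowing
in a statistical sense is older \cite{OW,Tu}.

The second and main ingredient is a {\em barrier}, made of two slow disks
with a fast one between them. No heat passes through a barrier, and
barriers occur at a density which is a negative power of $\log t$. The
heat flow can therefore be expressed through their births and deaths.
Insulating regions are used in a similar way for disordered chains in
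\cite{DHO}, where they are static. Ours have a finite life, and we prove
that their births and deaths act as a noise with short memory. We do so by
splitting this noise into a part that forgets the past and a part that
forgets the future, in the spirit of Lyons and Zheng \cite{LZ}. No mixing
property of the motion between the barriers is needed.

We now describe the model. It is a chain with two-dimensional
displacements in which the one-body and the two-body potentials are both
hard walls. The cell $Q$ is the square $[0,1]^2$ with finitely many open
round scatterers removed. There are $N$ disks of unit mass and diameter
$d$. The center of the $x^{th}$ disk is at
\[
q_x+x\,(1+d-h,\,0)\,,\qquad q_x\in Q\,,
\]
its velocity is $v_x$, and its energy is $e_x=|v_x|^2/2$. The point $q_x$
moves freely and is reflected specularly at $\partial Q$, and two disks
collide elastically when their centers are at distance $d$. We assume:

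\begin{itemize}
\item {\bf H1 Chaotic cell}: The closed scatterers are disjoint, and if
one of them meets a side of the square then its center lies on that side.
The Sinai billiard on the torus $(\real/2{\bf Z})^2$, obtained by
reflecting $Q$ in the sides of the square, has finite horizon.
\item {\bf H2 Contact}: We have $0<h<\min(d,1/2)$. For some
$y_0\in(0,1)$ the four points $(0,y_0)$, $(h,y_0)$, $(1-h,y_0)$,
$(1,y_0)$ lie outside the closed scatterers.
\end{itemize}
For example, one can take scatterers of radius $2/5$ at the four corners,
one of radius $1/4$ at the center, $y_0=1/2$, and any $h<\min(d,1/4)$.
Only nearest neighbors can collide, and a disk cannot touch any other
while $q_x$ lies in the strip
\[
Q_0=Q\cap\big((h,1-h)\times\real\big)\,.
\]

The ends may be attached to reservoirs. At Poisson times of rate
$\gamma_L$ the velocity $v_1$ is {\em refreshed}, that is, replaced by an
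independent Maxwellian of temperature $T_L$. The same is done to $v_N$
with $\gamma_R$ and $T_R$. We allow any $\gamma_L,\gamma_R\in[0,1]$, so
the isolated Hamiltonian chain is included.

We choose units in which the equilibrium temperature is $1$. In
equilibrium the positions are uniformly distributed on the
non-overlapping configurations and the velocities are independent standard
Gaussians. The motion is almost surely defined for all times
\cite[Ch.~6]{CFS}. We denote its law by $\bP$. It is stationary and
invariant under the time reversal $(q(s),v(s))\mapsto(q(-s),-v(-s))$.

Let $\Phi_x(t)$ be the net energy passed from disk $x$ to disk $x+1$
during $[0,t]$. Our main result is

\begin{theorem}\label{main}
Assume {\bf H1} and {\bf H2}. There are an absolute constant $m$ and a
constant $C=C(Q,d,h)$ such that, for all $N\ge2$, $t\ge2$ and
$f\in\real^{N-1}$,
\[
\bE\Big[\Big(\sum_{x}f_x\Phi_x(t)\Big)^2\Big]\,\le\,
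C\,t\,(\log t)^m\sum_{x}f_x^2\,.
\]
\end{theorem}

To drive the chain out of equilibrium, we start disk $x$ at inverse
temperature $\beta_x=1+\lambda\theta_x$ and set $T_L=1/\beta_1$,
$T_R=1/\beta_N$. We write $\bE_\lambda$ for the corresponding
expectation. The entropy production is
$\sum_x(\beta_{x+1}-\beta_x)\Phi_x(t)$, so Theorem \ref{main} bounds its
fluctuations to leading order in $\lambda$. For the mean heat flow it
gives

\begin{theorem}\label{fourier}
Assume {\bf H1} and {\bf H2}, and let $N\ge2$, $t\ge2$.

(a) Let $\theta_x=(x-1)/(N-1)$, so that $T_L-T_R=\lambda+O(\lambda^2)$,
and let $J=\frac1{t(N-1)}\sum_x\Phi_x(t)$ be the average current. Then
\[
\frac{d}{d\lambda}\bE_\lambda[J]\Big|_{\lambda=0}=\frac{\kappa_N(t)}{N-1}\,,
\qquad
\kappa_N(t)\equiv\frac{\bE\big[(\sum_x\Phi_x(t))^2\big]}{2t(N-1)}
\,\le\,C(\log t)^m\,.
\]

(b) Let $\theta_y=0$ for $y\le x$ and $\theta_y=1$ for $y>x$. Then for
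every integer $1\le\ell<N$
\[
0\,\le\,\frac{d}{d\lambda}\bE_\lambda[\Phi_x(t)]\Big|_{\lambda=0}\,\le\,
C\Big(\ell+\frac{t(\log t)^m}{\ell}\Big)\,.
\]
\end{theorem}

For the isolated chain $\kappa_N(t)$ is the Green-Kubo conductivity with
time cutoff $t$. With reservoirs, part (a) says that the conductance is
$O((\log N)^m/N)$ over times as long as any power of $N$, hence far beyond
the diffusive time $N^2$. Part (b) says that two long chains at slightly
different temperatures exchange heat at most $C\sqrt t\,(\log t)^{m/2}$
per unit temperature difference. The heat equation predicts $\sqrt t$.

These results are not the whole of Fourier's law. We do not remove the
logarithm and we prove no lower bound. We also do not treat the limit
$t\to\infty$ at fixed $N$, finite temperature differences, or the smooth
potentials of \cite{RT}.

\section{Fluctuations of the heat flow}

Constants $c,C>0$ may depend on $Q,d,h$ and change from line to line. A
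constant $C$ that appears as a power, as in $\eta^{-C}$ or $\tau^C$, is
absolute.

\subsection{Slow disks and locality}

We begin with two properties of the equilibrium state. Both hold because
a disk in $Q_0$ imposes no constraint on its neighbors.

First, given all other disks, the positions of any $k$ disks are uniform
on a set which contains $Q_0^k$. On this set their density lies between
$|Q|^{-k}$ and $|Q_0|^{-k}$.

Second, $q_1,\dots,q_N$ is a Markov chain. Its transition density to an
allowed point $q'$ is proportional to the volume left to the subsequent
disks. This volume is maximal for $q'\in Q_0$, so the density is at least
$1/|Q|$ on $Q_0$. By Doeblin's condition and the covariance inequality
for $\phi$-mixing sequences \cite{IL},
\begin{equation}\label{static}
|\Cov(A,B)|\le Ce^{-cD}\|A\|_2\|B\|_2
\end{equation}
if $A$ depends on the initial states of the disks $y\le x$ and $B$ on
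those of the disks $y\ge x+D$. Here $A$ may also depend on the randomness
of the left reservoir and $B$ on that of the right one.

Fix a closed ball of radius $2r$ in the interior of $Q_0$. We call a disk
$x\notin\{1,N\}$ {\em $t$-parked} if at time $0$ it is within $r$ of the
center of this ball and has speed at most $r/t$. Such a disk has no
collision during $[0,t]$, so it cuts the chain in two. For $t\ge1$ a disk
is $t$-parked with probability at least $c/t^2$, whatever the states of
the others.

\begin{lemma}\label{local}
Let $t\ge1$.

(a) Suppose that $A$ depends only on the trajectories of the disks
$y\le x$, and $B$ only on those of the disks $y\ge x+D$, during a common
time interval of length $t$. Then
$|\Cov(A,B)|\le Ce^{-cD/t^2}\|A\|_4\|B\|_4$.

(b) $\bE[\Phi_x(t)]=0$ and $\|\Phi_x(t)\|_4\le Ct^2$.

(c) $\|\Phi_x(t)\|_2^2\le C(t+N-x)$.
\end{lemma}

\begin{proof}
(a) We may take the interval to be $[0,t]$. Multiply $A$ by the indicator
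that the first third of the gap contains a $t$-parked disk, and $B$ by the
same indicator for the last third. Each indicator vanishes with
probability at most $Ce^{-cD/t^2}$, and Eq.~\eqref{static} applies to the
two products. H\"older's inequality gives the claim.

(b) The mean vanishes by time reversal. By conservation of energy,
$|\Phi_x(t)|$ is at most the sum of the energies of the refreshed
velocities and of those $e_y(0)$ for which no disk strictly between $y$
and $x$ is $t$-parked. The $L^4$ norm of this sum is at most
$Ct+C\sum_De^{-cD/t^2}\le Ct^2$.

(c) Let $e^{\rm old}$ and $e^{\rm new}$ be the values of $e_N$ before and
after a refresh. Then
\[
\Phi_x(t)=\sum_{y>x}\big(e_y(t)-e_y(0)\big)+\sum(e^{\rm old}-1)
-\sum(e^{\rm new}-1)\,.
\]
At a given time the $e_y$ are independent with mean and variance $1$. The
last sum is centered with variance $\gamma_Rt$, and by time reversal the
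middle sum has the same law.
\end{proof}

\begin{lemma}\label{reduce}
It suffices to prove Theorem \ref{main} for $t\ge t_0$ and $N\le t^5$,
where $t_0=t_0(Q,d,h)$ is as large as we wish.
\end{lemma}

\begin{proof}
Lemma \ref{local} gives
$|\bE[\Phi_x(t)\Phi_y(t)]|\le Ct^4e^{-c|x-y|/t^2}$, which settles the case
$t\le t_0$. For $t\ge t_0$ divide the bonds into consecutive groups $I_k$
of $L=\lceil t^4\rceil$ bonds, the last one possibly shorter, and put
$S_k=\sum_{x\in I_k}f_x\Phi_x(t)$. The same bound gives
\[
\bE\Big[\Big(\sum_kS_k\Big)^2\Big]\le3\sum_k\bE[S_k^2]+C\sum_xf_x^2\,.
\]
Among the $L$ disks just to the left of the disks of $I_k$, select the
{\em leftmost} $t$-parked one. Among the $L$ disks just to the right,
select the {\em rightmost} one. On a side with at most $L$ disks, keep the
end of the chain instead. The selection fails with probability at most
$2e^{-ct^2}$. By Lemma \ref{local}(b) this event contributes at most
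$C\sum_{I_k}f_x^2$ to $\bE[S_k^2]$.

The selection reveals nothing about the disks between the selected ones.
Conditionally on it, they form an equilibrium chain of at most
$3L+1\le t^5$ disks. This chain evolves on its own during $[0,t]$, with
reservoir rate $0$ next to a selected disk. The theorem for this shorter
chain bounds the rest of $\bE[S_k^2]$.
\end{proof}

From now on $t\ge t_0$ and $N\le t^5$. We set
\begin{equation}\label{scales}
\tau=(\log t)^2\,,\qquad \varepsilon=\tau^{-2}\,,\qquad
\eta=e^{-(\log t)^{3/2}}\,.
\end{equation}
We call a quantity {\em negligible} if it is $O(t^{-n})$ for every $n$,
uniformly in $N$, in the rates, and in the sites and times involved. Thus
$\eta^c$ and $\eta^{-C}e^{-c\tau}$ are negligible.

\subsection{Stability under small kicks}

Let $z=(q,v)\in\real^{4N}$ denote the state of the chain, and let
$\xi\in\real^{4N}$. The {\em kicked process} follows the equilibrium
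process up to time $0$, jumps from $z$ to $z+\xi$, and then follows the
dynamics again. If $z+\xi$ is not an allowed state the process is
undefined, and we give all its functionals the value $0$.

\begin{prop}\label{kick}
There is an absolute constant $K$ with the following property. If
$|\xi|\le\eta^K$, then the equilibrium and the kicked process on
$[-2t,2t]$ can be coupled so that, with probability at least
$1-\eta^{1/2}$:

(a) they have the same refresh times and the same sequence of collisions;

(b) the times of corresponding collisions, and the states just before and
just after them, differ by at most $\eta$;

(c) the states differ by at most $\eta$ at all times which are farther
than $\eta$ from the collisions of the equilibrium trajectory.
\end{prop}

\begin{proof}
{\em Step 1: good trajectories.} The configuration $q\in\real^{2N}$ moves
as a billiard outside $O(N)$ convex obstacles, which are half-spaces and
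round cylinders. Let $g_\nu$ be the signed distance to the $\nu^{th}$
obstacle. Take a regular grid on $[-2t,2t]$ which contains $0$ and has
mesh between $\eta^3/2$ and $\eta^3$. Add the refresh times, and call the
resulting points $-2t=s_0<\dots<s_n=2t$. A trajectory is {\em good} if
\begin{itemize}
\item[(i)] $|v|\le\eta^{-1}$ throughout, $n\le\eta^{-4}$, and
$s_k-s_{k-1}\ge\eta^6$ for all $k$;
\item[(ii)] at each collision with one obstacle, all others are at distance
at least $\eta$;
\item[(iii)] $|\dot g_\nu|\ge\eta$ whenever $g_\nu=0$ or $g_\nu=\eta^5$;
\item[(iv)] $g_\nu>\eta^5$ at the times $s_k$, for all $\nu$ and $k$.
\end{itemize}
Conditions (i) and (iv) fail with probability $O(Nt\eta^2)$. For (ii) and
(iii), recall that the mean rate at which a hypersurface is hit is the
integral over it of the equilibrium density times the normal speed. The
joint density of the positions of any four disks is bounded. Hence (iii)
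fails with probability $O(Nt\eta^2)$. For $\nu\neq\nu'$ the set
$\{g_\nu=0,\ g_{\nu'}<\eta\}$ has surface measure $O(\eta)$ in the
coordinates of the disks involved. For two walls of the same cell this
holds because they are disjoint or meet at right angles. In all other
cases one can translate a disk, or a pair in contact, so that $g_\nu$ is
unchanged and $g_{\nu'}<\eta$ only for a set of translations of area
$O(\eta)$. Hence (ii) fails with probability $O(N^2t\eta)$. Altogether a
trajectory is good with probability at least $1-\eta^{2/3}$.

On a free flight of a good trajectory,
$0\le\ddot g_\nu\le C\eta^{-2}$. By (ii)--(iv), a trajectory that enters
$\{g_\nu\le\eta^5\}$ therefore hits that obstacle within a time $2\eta^4$,
and then leaves. Also $q$ moves by at most $\eta^2$ during
$[s_{k-1},s_k]$. So in this interval either the trajectory keeps a
distance $\eta^5$ from all obstacles, or it has exactly one collision. This
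collision has normal speed at least $\eta$ and is at least $\eta^6$ away
from the ends of the interval.

Let $z_k$ be the state just after $s_k$, and let $F_k$ be the billiard flow
over the time $s_k-s_{k-1}$. It follows that $F_k$ and its collision data
are smooth on a ball of radius $\eta^{C}$ around $z_{k-1}$, with first and
second derivatives at most $\eta^{-C}$.

{\em Step 2: a boundary value problem.} We condition on the refresh times.
For $Z=(z_0,\dots,z_n)$, let $G(Z)$ consist of the positions in $z_0$, the
positions in $z_n$, and the defects $z_k-F_k(z_{k-1})$, $1\le k\le n$.
There is one modification. If $s_k$ is a refresh time, the two components
of the defect that belong to the refreshed velocity are replaced by the
position of the refreshed disk in $z_k$. Thus $G$ has $4N(n+1)$
components. We claim that at a good trajectory
\begin{equation}\label{inverse}
\|DG^{-1}\|\le\eta^{-C}\,.
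\end{equation}

Suppose that $|DG\,\delta Z|\le1$. Propagate each $\delta z_{k-1}$ over
$[s_{k-1},s_k)$ by the linearized flow. This gives
$(\delta q(s),\delta v(s))$, and we put $M=\sup(|\delta q|+|\delta v|)$.
We use the classical monotonicity of $\delta q\cdot\delta v$ \cite{LW}. In
free flight its derivative is $|\delta v|^2$. At a collision $\delta q$ is
reflected isometrically, and $\delta q\cdot\delta v$ increases by
\[
2|\dot g_\nu|\,\langle\delta q_c,\nabla^2g_\nu\,\delta q_c\rangle\ge0\,,
\]
where $\delta q_c$ is the displacement of the point of impact. At a grid
point $\delta q$ and $\delta v$ jump by at most $1$, except for a
refreshed velocity. For the refreshed disk, the part of $\delta q$ has size
at most $2$ on both sides. So $\delta q\cdot\delta v$ jumps by at most $CM$
at each grid point, and its size is at most $M$ at the two ends. Therefore
\[
\int_{-2t}^{2t}|\delta v|^2\,ds\le CnM\,.
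\]
Since $\delta v$ is constant on intervals of length at least $\eta^6$, we
get $\sup|\delta v|\le C\eta^{-5}M^{1/2}+1$. Moreover
$\sup|\delta q|\le n+1+4t\sup|\delta v|$. Hence $M\le\eta^{-C}$, which
proves Eq.~\eqref{inverse}.

By the inverse function theorem, $G$ is injective on a ball of radius
$\eta^{C}$ around a good $Z$. If $K$ is large, this ball contains a point
$Z'$ with $|Z'-Z|\le\eta^{K-C}$ such that $G(Z')$ equals $G(Z)$, except
that the defect at time $0$ is $\xi$. This $Z'$ is a kicked trajectory,
and the pair $Z,Z'$ satisfies (a)--(c).

{\em Step 3: the law of $Z'$.} Both kinds of trajectories are
parametrized by the data $U$, consisting of $z_0$ and the refreshed
velocities. For both processes $U$ has the same density $\rho$, which is
constant in the allowed positions and Gaussian in the velocities. Let
$\Psi$ map the data of a good $Z$ to the data of $Z'$.

The map $\Psi$ is injective. Indeed, two good trajectories with the same
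$Z'$ are within $2\eta^{K-C}$ of each other and have the same value of $G$.

Let $Y(U)$ list the positions that occur in $G$, evaluated on the
trajectory with data $U$. Let $Y_\xi(U)$ be the same list for the kicked
trajectory. Then locally $\Psi=Y_\xi^{-1}\circ Y$. The change of variables
from $Z$ to $U$ and the retained defects is triangular with determinant
$\pm1$. Thus $|\det DY|=|\det DG(Z)|$ and $|\det DY_\xi|=|\det DG(Z')|$.
The dimension, $\|DG^{-1}\|$ and $\|D^2G\|$ are all at most $\eta^{-C}$.
For $K$ large we conclude that
\[
|\det D\Psi|=\frac{|\det DG(Z)|}{|\det DG(Z')|}=1+O(\eta)\,,\qquad
\frac{\rho\circ\Psi}{\rho}=1+O(\eta)\,.
\]
So $\Psi$ maps the restriction of $\rho$ to the good set to a measure with
density at most $(1+C\eta)\rho$. Consequently there is a coupling of two
copies $U,U'$ of $\rho$ in which $U$ is good and $U'=\Psi(U)$ with
probability at least $\rho({\rm good})/(1+C\eta)$. Averaging over the
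refresh times ends the proof.
\end{proof}

\subsection{Barriers}

A {\em block} is a set of three consecutive disks containing neither $1$
nor $N$. We call them the left guard, the middle disk and the right guard,
and we denote their total energy by $E$. Writing $q=(X,Y)$ for a position
in the cell, we describe the guards by the coordinates
\[
\begin{array}{lll}
\mbox{left guard:}& p=(X-1+h,\;Y-y_0)\,,& v=\dot p\,,\\[2pt]
\mbox{right guard:}& p=(h-X,\;Y-y_0)\,,& v=-\dot p\,.
\end{array}
\]
From now on the subscripts $1,2$ on $p$, $u$, $v$, $n$ denote components. A
guard with $p$ small lies in $Q_0$ exactly when $p_1<0$.

Let $0\le b(p,v)\le1$ be a smooth function supported in the box
\begin{equation}\label{box}
-3\varepsilon\tau\le p_1\le-2\varepsilon\tau\,,\quad |p_2|\le\varepsilon\,,
\quad-2\varepsilon\le v_1\le-\varepsilon\,,\quad|v_2|\le\varepsilon^3\,,
\end{equation}
and equal to $1$ on the concentric box of half the size. This and the
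other bump functions below are rescalings of fixed functions, so their
first three derivatives are at most $\tau^C$. Let $0\le a\le1$ be smooth,
supported in $[1,4]$ and equal to $1$ on $[2,3]$. The {\em barrier
function} of the block is
\[
\chi=b_L\,b_R\,a(E)\,,
\]
where $b_L$ and $b_R$ are the values of $b$ on the two guards.

If the left guard is in the box \eqref{box} at time $0$, it moves freely
in $Q_0$ during $(-\tau,5\tau]$. If the right guard is, it moves freely in
$Q_0$ during $[-5\tau,\tau)$. In particular $\chi=0$ near any time at which
a guard collides. So $\chi$ is continuously differentiable along
trajectories, and
\[
\dot\chi=\alpha+\alpha^*\,,\qquad
\alpha=(v\cdot\nabla_pb)_L\,b_R\,a(E)\,,\qquad
\alpha^*=-b_L\,(v\cdot\nabla_pb)_R\,a(E)\,.
\]
Reflecting the chain and reversing time preserves our assumptions and turns
$\alpha^*$ into $-\alpha$. It is therefore enough to study $\alpha$.

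We will compare $\alpha$ with a function of an earlier collision, in which
the middle disk grazes the left guard and nearly reverses its velocity. A
collision of these two disks is described by five data $(s,p,u,v,w)$. Here
$s$ is its time, $p$ is the position of the guard, and $u$, $v$ are the
incoming and outgoing velocities of the guard. The unit vector from the
guard to the middle disk is then $n=(u-v)/|u-v|$. The last datum $w$ is the
tangential velocity of the middle disk, whose velocity is
\begin{equation}\label{middle}
V=(v\cdot n)n+wn^\perp\ \mbox{ before}\,,\qquad
V=(u\cdot n)n+wn^\perp\ \mbox{ after}\,.
\end{equation}

Let $\rho_1$ be a smooth probability density on
$[\varepsilon^2,2\varepsilon^2]$, and $\rho_2$ a smooth even probability
density on the disk of radius $\varepsilon^3$ in $\real^2$. Put
\begin{align*}
k(p,u,v)&=-\tfrac12\,|v_1|\,\rho_1(p_1)\,\rho_2(u+v)\,,\\
\Omega(s,p,u,v)&=(\partial_s+u\cdot\nabla_p)\big[b(p-sv,v)\,k(p,u,v)\big]\,.
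\end{align*}

\begin{lemma}\label{ident}
For all $p^0\in\real^2$,
\[
\int\Omega(s,p^0+su,u,v)\,ds=0\,,\qquad
\iint\Omega(s,p^0+sv,u,v)\,ds\,du=v\cdot\nabla_pb(p^0,v)\,.
\]
\end{lemma}

\begin{proof}
The first integrand is the derivative in $s$ of a compactly supported
function. The second is
$k\,(u-v)\cdot\nabla_pb(p^0,v)+b(p^0,v)\,u_1\partial_{p_1}k$. Along the
line $p^0+sv$ we have $\int k\,ds=-\frac12\rho_2(u+v)$ and
$\int\partial_{p_1}k\,ds=0$. Finally $\int(u-v)\rho_2(u+v)\,du=-2v$.
\end{proof}

We define a functional of the trajectory of the block by
\begin{equation}\label{omega}
\omega=\frac{2\pi|Q|}{d}\sum\max(w,0)\,\Omega(s,p,u,v)\,a(E(s))\,b_R(0)\,,
\end{equation}
where the sum runs over the collisions of the left guard with the middle
disk.

\begin{lemma}\label{geometry}
Let $(s,p,u,v)\in\supp\Omega$ and $|w|\le3$. Let the two disks move on
straight lines before and after a collision with these data, and let
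$s_-<s<s_+$ be the two times at which the guard has $p_1=0$. Then
\[
-3\tau-1\le s_-<s_+\le-\tau\,.
\]
During $[s_-,s_+]$ neither disk meets a wall or can touch a third disk.
During the rest of $[-5\tau,5\tau]$ the guard is in the interior of $Q_0$.
\end{lemma}

\begin{proof}
The point $(p-sv,v)$ lies in the box \eqref{box}, so
$s_+\in[-3\tau,-\tau]$. Also $p_1\in[\varepsilon^2,2\varepsilon^2]$ and
$|u+v|\le\varepsilon^3$. Hence $s_+-s_-\le5\varepsilon$,
$p_2=O(\varepsilon)$, $n_2=O(\varepsilon^2)$ and
$1-n_1=O(\varepsilon^4)$. During $[-5\tau,5\tau]$ the guard stays within
$O(\varepsilon\tau)=O(1/\tau)$ of $(1-h,y_0)$. By {\bf H2} this proves the
claims about the guard.

At time $s$ the distance from the middle disk to the left side of its cell
is $p_1-d(1-n_1)\ge\varepsilon^2/2$. By Eq.~\eqref{middle} its horizontal
velocity is $v_1+O(\varepsilon^2)<0$ before the collision and
$u_1+O(\varepsilon^2)>0$ after it. So this distance is smallest at time
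$s$. During $[s_-,s_+]$ the middle disk stays within $O(\varepsilon)$ of
$(0,y_0)$, away from the scatterers and from the right guard.
\end{proof}

Suppose that a term of Eq.~\eqref{omega} is not zero. Then $E(s)\le4$, so
$|w|\le3$, and the motion described in Lemma \ref{geometry} is the true
one. Thus
\begin{equation}\label{isolated}
\begin{array}{l}
\mbox{during $[-4\tau,\tau/2]$ the right guard has no collision,}\\
\mbox{and the left guard has only this one.}
\end{array}
\end{equation}
In particular the sum has at most one non-zero term, and
$|\omega|\le\tau^C$. Moreover $w\ge1$ in that term, because $E\ge1$ and all
other velocity components in the block are $O(\varepsilon)$.

Next we regard $\omega$ as a function of the state of the middle disk. Fix
a line of motion for the right guard which is in the box \eqref{box} at
time $0$. Fix also an incoming line $s\mapsto p^0+su$ for the left guard
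which occurs in $\supp\Omega$. It determines $s_-$. For a state $(q,V)$ of
the middle disk at time $s_-$, let the two disks move on straight lines.
Let $\varphi_-(q,V)$ be the term of Eq.~\eqref{omega} that belongs to their
collision, or $0$ if they do not collide.

In the same way, fix an outgoing line $s\mapsto p^0+sv$ with $(p^0,v)$ in
the box. Define $\varphi_+(q,V)$ from the state of the middle disk at time
$s_+$ by moving backward. Let $\langle\cdot\rangle_r$ denote the uniform
average over $q\in Q$ and $|V|=r$.

\begin{lemma}\label{average}
The functions $\varphi_\pm$ vanish near $\partial Q$, vanish unless
$1\le|V|\le3$, and have Lipschitz norm at most $\tau^C$. For every $r$,
\[
\langle\varphi_-\rangle_r=0\,,\qquad
\langle\varphi_+\rangle_r=v\cdot\nabla_pb(p^0,v)\,b_R(0)\,a(E)\,,
\]
where $E$ is the energy of the block when the middle disk has speed $r$.
\end{lemma}

\begin{proof}
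The statements on the support follow from Lemma \ref{geometry} and the
factor $a(E)$. On the support the normal relative speed is
$|u-v|\ge\varepsilon$. So the collision data are smooth functions of
$(q,V)$ there, with derivatives at most $\tau^C$.

For a fixed incoming line, $(q,V)$ and $(s,v,w)$ determine each other. Let
$\vartheta$ be the angle of $n$ and let $\sigma=(u-V)\cdot n=|u-v|$. At
fixed $V$ the collision cylinder gives
$dq=d\cdot\sigma\,d\vartheta\,ds$. At fixed $\vartheta$ we have
$dV=d\sigma\,dw$. Since $v=u-\sigma n$, we have
$\sigma\,d\sigma\,d\vartheta=dv$. Therefore
\[
dq\,dV=d\cdot ds\,dv\,dw\,.
\]
For a fixed outgoing line the same holds with $du$ in place of $dv$. Now
\[
\langle\varphi\rangle_r=\frac1{2\pi|Q|}\int\varphi\;
\delta\Big(\frac{|V|^2-r^2}2\Big)\,dq\,dV\,.
\]
Integrating the delta function over $w>0$ produces a factor $1/w$. This
cancels the factor $w$ in Eq.~\eqref{omega}, and $a(E)b_R(0)$ is constant on
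the shell. What remains is $\iint\Omega\,ds\,dv$ along the incoming line,
or $\iint\Omega\,ds\,du$ along the outgoing one. Lemma \ref{ident} gives the
result.
\end{proof}

\subsection{Decay of correlations for barriers}

The only mixing result we use is the following one, due to Baladi, Demers
and Liverani \cite[Corollary 1.3]{BDL}. Let $S^s$ be the unit speed
billiard flow on a two-dimensional torus with finite horizon and with
finitely many disjoint convex $C^3$ scatterers of positive curvature. Let
$\langle\cdot\rangle$ be the normalized Lebesgue average on its phase space.
Then for Lipschitz functions $F$ and $\varphi$
\begin{equation}\label{mixing}
\big|\langle F\cdot\varphi\circ S^s\rangle-\langle F\rangle\langle\varphi\rangle\big|
\le Ce^{-c|s|}\|F\|_{\rm Lip}\|\varphi\|_{\rm Lip}\,.
\end{equation}
By {\bf H1} and unfolding, Eq.~\eqref{mixing} holds for a single disk in
$Q$ if $F$ and $\varphi$ vanish near $\partial Q$.

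We call a function $g$ of the state of the chain a {\em coefficient} for a
given block if
\begin{itemize}
\item it depends on the three disks of the block only through $E$;
\item it depends only on disks within distance $\tau^C$ of the block;
\item its supremum and its Lipschitz constant are at most $\tau^C$.
\end{itemize}
With $\alpha$ and $g$ evaluated at time $0$, we write
\begin{equation}\label{split}
\alpha g=\psi^++\psi^-\,,\qquad\psi^+=\omega g\,,\qquad
\psi^-=(\alpha-\omega)g\,.
\end{equation}
The time translates $\psi^\pm(s)$ depend on the trajectory during
$[s-3\tau-1,s]$. The next lemma says that $\psi^+$ forgets the past and
$\psi^-$ forgets the future.

\begin{lemma}\label{decay}
Let $B=1$, or let $B=\tilde\psi^\pm(s)$, where $\tilde\psi^\pm$ is formed
from any block and coefficient. Then $\bE[\psi^+B]$ is negligible for
$-t\le s\le-5\tau$, and $\bE[\psi^-B]$ is negligible for $5\tau\le s\le t$.
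\end{lemma}

\begin{proof}
Let $\xi$ be a random kick which acts only on the position and velocity of
the middle disk. We give it the density $\eta^{-4K}\zeta(\xi/\eta^K)$, where
$\zeta$ is a fixed smooth probability density on the unit ball of
$\real^4$.

For $\psi^+$ we apply the kick at time $-4\tau$. The product $\psi^+B$ is
bounded by $\tau^C$. It depends on the states at the times $0$ and $s$ and
on the data of at most two collisions, with Lipschitz constant $\tau^C$. The
probability of a collision within $\eta$ of $0$ or $s$ is $O(N\eta)$. By
Proposition \ref{kick}, applied for each $\xi$, the kick changes
$\bE[\psi^+B]$ by a negligible amount. So we may work with the kicked
process.

Condition on the trajectory before the kick and on the randomness of the
reservoirs. This fixes $B$, and only $\xi$ remains random. We discard the
negligible event that the middle disk is within $2\eta^K$ of $\partial Q$ at
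the kick. By \eqref{isolated}, $\omega=0$ for all $\xi$ unless the two
guards are, at the kick, on lines of the kind used to define $\varphi_-$.
Assume that they are.

Then both guards stay in $Q_0$ until $s_-$. So the middle disk follows the
flow of a single cell for a time $s_-+4\tau\ge\tau-1$. By Lemma
\ref{geometry} and \eqref{isolated}, $\omega$ is the value of $\varphi_-$ on
its state at time $s_-$.

Moreover, if $\omega\ne0$ the block does not touch the other disks up to
time $0$. These disks then reach the state they would reach if the block
were absent, and this state does not depend on $\xi$. In the product
$\omega g$ we may therefore replace $g$ by a function of the speed $r$ of
the middle disk after the kick.

For each $r\in[1,3]$ we apply Eq.~\eqref{mixing}, with $F$ the density of
the kicked state restricted to the speed $r$. Here
$\|F\|_{\rm Lip}\le C\eta^{-5K}$, and $\langle\varphi_-\rangle_r=0$ by Lemma
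\ref{average}. Integrating over $r$, we find that the average of $\omega g$
over $\xi$ has size at most $\tau^C\eta^{-5K}e^{-c\tau}$. This is
negligible.

For $\psi^-$ we use Proposition \ref{kick} with time reversed. We keep the
trajectory after time $1$, which fixes $B$. We add $\xi$ at time $1$ and run
the dynamics backward, conditioning and discarding as before. Both $\alpha$
and $\omega$ vanish unless the lines of the two guards are in the box
\eqref{box} at time $0$. If they are, the block is isolated during
$(s_+,1]$. Hence $\alpha$ and $g$ depend on $\xi$ only through the speed
$r$. Also $\omega$ is the value of $\varphi_+$ on the state of the middle
disk at time $s_+\le-\tau$. By Lemma \ref{average},
$\langle\varphi_+\rangle_r=\alpha$. So Eq.~\eqref{mixing} shows that the
average of $(\alpha-\omega)g$ over $\xi$ is negligible.
\end{proof}

\begin{prop}\label{noise}
Let $\chi_x$ be the barrier function of the block with middle disk $x$, and
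let $g_x$ be a coefficient for this block, with bounds uniform in $x$. Then
for all real $f_x$
\[
\bE\Big[\Big(\int_0^t\sum_xf_x\,\dot\chi_x(s)\,g_x(s)\,ds\Big)^2\Big]\le
t\,\tau^C\sum_xf_x^2\,.
\]
\end{prop}

\begin{proof}
The symmetry that turns $\alpha^*$ into $-\alpha$ preserves the class of
coefficients. By Eq.~\eqref{split} and the triangle inequality, it suffices
to prove the bound with $\dot\chi_xg_x$ replaced by $\psi_x^+$, and
separately by $\psi_x^-$. Write $\psi_x$ for either choice.

By Lemma \ref{decay} and stationarity, $\bE[\psi_x]$ is negligible, and so
is $\bE[\psi_x(s)\psi_y(s')]$ for $5\tau\le|s-s'|\le t$. Since $N\le t^5$,
all these terms together contribute at most $C\sum f_x^2$. For
$|s-s'|<5\tau$, Lemma \ref{local}(a) with an interval of length $10\tau$
gives
\[
|\Cov(\psi_x(s),\psi_y(s'))|\le\tau^C
\exp\big(-c\,\max(|x-y|-\tau^C,0)/\tau^2\big)\,.
\]
The sum of the right side over $y$ is at most $\tau^C$. The pairs $(s,s')$
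in question have measure at most $10\,t\tau$, and the claim follows.
\end{proof}

\subsection{Heat flow and linear response}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that at time $0$ a block has $E\in[2,3]$, and that both its guards
lie in the box concentric with \eqref{box} of a quarter of the size. Then
$\chi=1$ during $[0,1]$. Given all other disks, this has probability at
least $\tau^{-C_1}$, with $C_1$ absolute. Put
$R=\lceil\tau^{C_1+1}\rceil$.

There are at most $3R$ bonds with $x+3R\ge N$. By Lemma \ref{local}(c) and
the Cauchy-Schwarz inequality, their part of the sum satisfies the required
bound. We may therefore assume that $f_x=0$ for these bonds.

For any other bond $x$, consider the $R$ blocks
$\{x+3i-2,\,x+3i-1,\,x+3i\}$, $1\le i\le R$. Let $\chi^i$ be their barrier
functions and $E^i$ their energies. Define
\[
\pi^0=1\,,\qquad\pi^i=\prod_{l\le i}(1-\chi^l)\,,\qquad
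P_x=\sum_{i=1}^R\pi^i\,\min(E^i,\tau)\,.
\]
Thus $P_x$ is a smoothed version of the energy stored between the bond $x$
and the first barrier to its right.

Let $\mathcal A$ be the event that, for all these $x$ and throughout
$[0,t]$, we have $\pi^R=0$ and $E^i\le\tau$ for all $i$. In a given unit
time interval the first condition fails for a given $x$ with probability at
most $(1-\tau^{-C_1})^R\le e^{-\tau}$. The second fails only if some disk has
energy above $\tau/3$ at time $0$, or just after a collision or a refresh.
The mean number of such events is at most $CNte^{-c\tau}$. So
$\bP(\mathcal A^c)$ is negligible. By Lemma \ref{local}(b) and the
Cauchy-Schwarz inequality, $\mathcal A^c$ contributes at most $C\sum f_x^2$
to the second moment.

On $\mathcal A$ we use $dE^i=d\Phi_{x+3i-3}-d\Phi_{x+3i}$ and sum by parts:
\[
\sum_{i=1}^R\pi^i\,dE^i=d\Phi_x-\sum_{i=1}^R\pi^{i-1}\chi^i\,d\Phi_{x+3i-3}
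-\pi^R\,d\Phi_{x+3R}=d\Phi_x\,.
\]
The middle sum vanishes because a collision across the bond $x+3i-3$
involves the left guard of the $i^{th}$ block, and then $\chi^i=0$. Hence on
$\mathcal A$
\begin{equation}\label{key}
\Phi_x(t)=P_x(t)-P_x(0)+\sum_{j=1}^R\int_0^t\dot\chi^j\,g^j\,ds\,,
\end{equation}
where
\[
g^j=\sum_{i=j}^R\min(E^i,\tau)\prod_{l\le i,\;l\ne j}(1-\chi^l)\,.
\]

Multiply Eq.~\eqref{key} by $f_x$ and sum over $x$. The function $P_x$ is
bounded by $R\tau$ and depends on $3R$ consecutive disks. By
Eq.~\eqref{static}, the variance of $\sum f_xP_x$ is at most
$\tau^C\sum f_x^2$. The function $g^j$ is a coefficient for the $j^{th}$
block, so Proposition \ref{noise} applies for each fixed $j$. Summing the
$L^2$ norms over $j\le R$ we obtain
\[
\bE\Big[\Big(\sum_xf_x\Phi_x(t)\Big)^2\Big]\le t\,\tau^C\sum_xf_x^2\,.
\]
Since $\tau=(\log t)^2$, Lemma \ref{reduce} completes the proof.
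\end{proof}

We end with the linear response.

\begin{proof}[Proof of Theorem \ref{fourier}]
The law of the trajectory on $[0,t]$ under $\bE_\lambda$ has a density with
respect to $\bP$. It is a product of ratios of Maxwellians, one for each
disk and one for each refresh. This density is differentiable in $L^2(\bP)$
at $\lambda=0$, with derivative
\[
S=-\sum_x\theta_x\big(e_x(0)-1\big)-\theta_1\sum_L(e^{\rm new}-1)
-\theta_N\sum_R(e^{\rm new}-1)\,.
\]
The last two sums run over the refreshes at the two ends. Reversing time on
$[0,t]$ turns $S$ into the same expression $S^*$ with $e_x(t)$ and
$e^{\rm old}$. By conservation of energy,
\[
S-S^*=W\equiv\sum_x(\theta_{x+1}-\theta_x)\,\Phi_x(t)\,.
\]
Since $W$ is odd under this reversal,
\[
\frac d{d\lambda}\bE_\lambda[W]\Big|_{\lambda=0}=\bE[WS]=\frac12\,\bE[W^2]\,.
\]

In case (a) we have $W=tJ$, and we apply Theorem \ref{main} with $f_x=1$.

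In case (b) we have $W=\Phi_x(t)$. Take an interval of $\ell$ bonds
containing $x$. By Theorem \ref{main}, the average of $\Phi_y(t)$ over this
interval has second moment at most $Ct(\log t)^m/\ell$. It differs from
$\Phi_x(t)$ by a sum $\sum c_y(e_y(t)-e_y(0))$ over fewer than $\ell$ disks,
with $|c_y|\le1$. This sum has second moment at most $4\ell$.
\end{proof}

\end{document}
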